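\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Hv}{\mathbf{H}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\LI}{\mathbf{LI}}
\newcommand{\tu}[1]{\boldsymbol{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\ }
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cl}{cl}

\title{The Join of Aperiodic Monoids with Groups Is Tame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the join $\A\vee\G$ of the varieties of finite aperiodic monoids and finite groups is hyperdecidable and $\kappa$-tame. Thus one can decide whether the system of equations attached to a finite directed graph, with regular constraints, has a solution modulo $\A\vee\G$, and a solvable system has a solution written with products and $(\omega-1)$-powers. More generally, each of these two properties passes from any variety of groups $\Hv$ to $\A\vee\Hv$.

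One step of the proof parallels the idea that Grosshans used for joins with $\LI$: surround a word with contexts that hide it from one variety and that the other variety can cancel. We combine it with a triangular description of the solutions of graph equations in free pro-aperiodic monoids.
\end{abstract}

\section{Introduction}

Algebraic automata theory turns questions about classes of regular languages into questions about varieties of finite monoids. The first such question is \emph{membership}: does a given monoid belong to the variety? An algorithm for it is often not enough, because the usual operations on varieties do not preserve decidability. This led Almeida~\cite{Alm99} to a stronger property. Attach a variable to each vertex and each edge of a finite directed graph, write the equation $xy=z$ for each edge $y$ from $x$ to $z$, and constrain each variable by a regular language. A variety is \emph{hyperdecidable} when one can decide whether such a system is solvable modulo that variety. Graphs made of parallel edges already express membership, separation and covering, while graphs with cycles are what one needs to compute semidirect products. The related notion of \emph{tameness}, due to Almeida and Steinberg~\cite{AS00}, asks for solutions given by explicit terms. See~\cite{Alm25} for a recent survey.

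Two varieties are central to the theory: the variety $\A$ of aperiodic monoids, which corresponds to the star-free languages~\cite{Sch65}, and the variety $\G$ of groups. The tameness of $\G$ is a form of Ash's theorem~\cite{Ash91,AS00}. For $\A$, Henckell~\cite{Hen88} solved the case of parallel edges, and one-vertex graphs and one further graph are treated in~\cite{HRSb}.

The \emph{join} $\V\vee\W$ of two varieties is the least variety containing both. It can be undecidable when $\V$ and $\W$ are decidable~\cite{ABR92}, even when $\V=\A$ and $\W$ consists of groups~\cite{AuS03}. Membership in $\A\vee\G$ is a long-standing question, for which McAlister, Steinberg, and Fountain, Gomes and Gould found criteria on special classes of semigroups (see~\cite{FGG09}). More is known when $\A$ is replaced by a much smaller variety. The join $\mathbf J\vee\G$ is decidable~\cite{AAZ99,Ste98}, and Almeida, Costa and Zeitoun~\cite{ACZ05} proved that $\mathbf J\vee\G$ and $\mathbf R\vee\G$ are tame. The latter is the closest published result to ours that we know of.

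In this paper, we solve arbitrary graph systems modulo $\A\vee\G$. We prove that \emph{if a variety of groups $\Hv$ is hyperdecidable, or $\kappa$-tame, then so is $\A\vee\Hv$}.

One step of our proof (Lemma~\ref{lem:contexts}) parallels Grosshans's study~\cite{Gro21} of joins $\V\vee\LI$, where $\LI$ is the variety of locally trivial semigroups. Between contexts $x^\omega y$ and $zt^\omega$, a word is invisible to $\LI$ and only its value in $\V$ matters. This describes the join exactly when $\V$ can, in a suitable sense, cancel the contexts, as groups always can. A cancellation property was used for the same purpose by Costa~\cite{Cos01}. With $\A$ in place of $\LI$, the contexts have to depend on the words to be hidden, and they have to respect the constraints. We therefore build them from loops of an automaton. The proof rests on two results.
\begin{enumerate}
\item\label{pt:one} Consider the tuples that satisfy given regular constraints and whose coordinates are equal modulo $\A$. Modulo $\G$, they form a computable finite union of Cartesian products of closures of regular languages. The contexts are what makes the coordinates independent.
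\item\label{pt:two} Every solution of a graph system modulo $\A$ can be written with finitely many parameters, in such a way that the equations follow from relations $zc=z$, where $c$ is a word in the parameters that precede $z$.
\end{enumerate}
Such relations can be enforced by inserting idempotent loops, which groups cancel again. We obtain an enumerable family of systems, independent of $\Hv$, such that the original system is solvable modulo $\A\vee\Hv$ exactly when one of them is solvable modulo $\Hv$.

Several ingredients are borrowed. We use Henckell's theorem, with the witnesses found by Almeida, Costa and Zeitoun~\cite{ACZ17}, who also insert idempotent loops by the pigeonhole principle. Applying that theorem to the product of a monoid with a group is in the spirit of Steinberg~\cite{Ste98}. Equidivisibility was applied to one-vertex graphs by Henckell, Rhodes and Steinberg~\cite{HRSb}, and our exchange argument for point~\ref{pt:two} is a compact variant of Nielsen reduction. The tameness of $\A$ itself, which is the case of trivial $\Hv$, was announced by Rhodes (see~\cite{AS00}); we do not assume it.

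\paragraph{Organisation of the article.}
After the preliminaries of Section~\ref{sec:prelim}, we prove point~\ref{pt:one} in Section~\ref{sec:bundles} and point~\ref{pt:two} in Section~\ref{sec:schemes}. Section~\ref{sec:join} combines them, and Section~\ref{sec:appl} derives hyperdecidability and tameness. Two standard lemmata are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

Background on varieties and profinite monoids can be found in~\cite{Alm95}. We write $[n]$ for $\{1,\dots,n\}$ and $\eps$ for the empty word. Alphabets and graphs are finite.

\paragraph{Varieties and pseudowords.}
A \emph{variety} is a class of finite monoids closed under finite products and division. A \emph{$\V$-morphism} is a morphism from $\Sigma^*$ to a monoid of the variety $\V$. \emph{Pseudowords} are the elements of the free profinite monoid $\widehat{\Sigma^*}$. Each morphism from $\Sigma^*$ to a finite monoid extends continuously to pseudowords, and we keep its name. The closure $\overline L$ of a regular language $L$ is open, and $\overline{LL'}=\overline L\,\overline{L'}$.

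We write $u=_\V v$ when all $\V$-morphisms agree on $u$ and $v$. Then $u=_{\V\vee\W}v$ holds if and only if $u=_\V v$ and $u=_\W v$. Compactness will often be used as follows: non-empty closed sets indexed by the $\V$-morphisms have a common point, provided the set for $\alpha\times\beta$ is always contained in those for $\alpha$ and $\beta$.

As usual, $w^\omega=\lim w^{n!}$ and $w^{\omega-1}=\lim w^{n!-1}$. The \emph{$\kappa$-words} are the pseudowords obtained from words by products and $(\omega-1)$-powers. Reading this power as inversion gives each $\kappa$-word $w$ a value $\gr(w)$ in the free group on $\Sigma$. Two $\kappa$-words have the same value exactly when they are equal modulo $\G$. Note that $\gr(w^\omega)=1$.

\paragraph{The free pro-aperiodic monoid.}
Let $F$ be the quotient of $\widehat{\Sigma^*}$ by $=_\A$, and let $\pi$ be the projection onto it. The monoid $F$ is compact and metrisable. For $s\in F$, the sequence $s^n$ converges to $s^\omega$, and $s^\omega s=ss^\omega=s^\omega$. The next facts are known (see~\cite{AC09,HRSb}).

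\begin{lemma}\label{lem:F}
Let $s,t,s',t'\in F$.
\begin{enumerate}
\item If $\pi(w)=st$, then $w=uv$ for pseudowords $u,v$ with $\pi(u)=s$ and $\pi(v)=t$.
\item If $st=s't'$, then there is $d\in F$ such that either $sd=s'$ and $t=dt'$, or $s'd=s$ and $t'=dt$.
\end{enumerate}
\end{lemma}

\paragraph{Automata.}
Automata are finite and nondeterministic. For states $p,q$, let $L_{p,q}$ be the language of the paths from $p$ to $q$, and write $p\xrightarrow{w}q$ when $w\in\overline{L_{p,q}}$. The \emph{transition morphism} $\varphi$ maps $w$ to the relation $\{(p,q)\mid p\xrightarrow{w}q\}$. As it is a morphism on pseudowords, $p\xrightarrow{uv}q$ holds exactly when $p\xrightarrow{u}r\xrightarrow{v}q$ for some state $r$.

A \emph{two-way path} is a path that may also traverse backwards any edge lying on a cycle, reading the inverse of its label. Its label is taken in the free group. For a regular language $L$, put
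\[
\langle L\rangle=\{\gr(w)\mid w\text{ is a $\kappa$-word in }\overline L\}.
\]
The following description is familiar from group separation (see~\cite{PZ23}).

\begin{lemma}\label{lem:twoway}
If an automaton, possibly with $\eps$-edges, accepts $L$, then $\langle L\rangle$ is the set of labels of its accepting two-way paths. Moreover, $\langle LL'\rangle=\langle L\rangle\langle L'\rangle$ for all regular $L,L'$.
\end{lemma}

\paragraph{Graph systems.}
A \emph{graph system} consists of a directed multigraph $\Gamma=(V,E)$ and a regular language $L_x\subseteq\Sigma^*$ for each $x\in V\cup E$. A \emph{$\V$-solution} is a family of pseudowords $u_x\in\overline{L_x}$ such that
\[
u_vu_e=_\V u_{v'}\qquad\text{for each edge }e\colon v\to v'.
\]
The variety $\V$ is \emph{hyperdecidable} if the existence of a $\V$-solution is decidable; its membership problem is then decidable too~\cite{Alm99}. It is \emph{$\kappa$-reducible} if every graph system with a $\V$-solution has one made of $\kappa$-words. It is \emph{$\kappa$-tame} if, in addition, it is recursively enumerable and $=_\V$ is decidable on $\kappa$-words given by terms.\footnote{The works we cite mostly use semigroups. Our results cover that setting, by taking constraints inside $\Sigma^+$. For varieties of groups the two settings are equivalent. Indeed, fix a letter $a$, replace each $L_v$ by $aL_v$, and replace each edge $e\colon v\to v'$ by edges from $v$ and $v'$ to a new vertex, these three being constrained by $L_ea$, $\{a\}$ and $\Sigma^+$ respectively. This preserves solvability, and also solvability by $\kappa$-words in view of Lemma~\ref{lem:twoway}.}

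\paragraph{Aperiodic pointlike sets.}
For a subset $T$ of a finite monoid $M$, let $T^\infty$ be the eventual value of the decreasing sequence $\bigcup_{k\ge n}T^k$. Let $\mathcal P(M)$ be the least family of subsets of $M$ that contains the singletons and is closed under products and under $T\mapsto T^\infty$. The first part of the next theorem is due to Henckell~\cite{Hen88} (see~\cite[Theorem~2.3]{HRSa}), and the second is~\cite[Theorem~3.1]{ACZ17}.

\begin{theorem}\label{thm:henckell}
Let $\psi\colon\Sigma^*\to M$ be a morphism onto a finite monoid.
\begin{enumerate}
\item The image under $\psi$ of a set of pseudowords that are equal modulo $\A$ is contained in a member of $\mathcal P(M)$.
\item Each member of $\mathcal P(M)$ is the image under $\psi$ of a set of $\kappa$-words that are equal modulo $\A$.
\end{enumerate}
\end{theorem}

Call a set of pairs of states of an automaton \emph{coherent} if there are pseudowords $w_{p,q}$, all equal modulo $\A$, with $p\xrightarrow{w_{p,q}}q$ for each of its pairs. By Theorem~\ref{thm:henckell} for the transition morphism, this means that the set is contained in the union of the relations in some $T\in\mathcal P(M)$. So coherence is decidable, and the witnesses can be chosen to be $\kappa$-words.

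\section{Bundles and their values in groups}\label{sec:bundles}

In this section, we determine what groups can see of pseudowords that aperiodic monoids cannot distinguish. Fix $n\ge1$ and an automaton without $\eps$-edges, with set of states $Q$. Bold letters denote $n$-tuples, on which operations are performed coordinatewise.

\begin{definition}
A \emph{bundle} from $\tu p\in Q^n$ to $\tu q\in Q^n$ is a tuple $\tu u$ of pseudowords such that $p_j\xrightarrow{u_j}q_j$ for all $j$ and $\pi(u_1)=\dots=\pi(u_n)$. This common value is denoted by $\pi(\tu u)$. A \emph{$\kappa$-bundle} is a bundle of $\kappa$-words.
\end{definition}

The existence of a bundle from $\tu p$ to $\tu q$ is a decidable preorder on $Q^n$, and it implies the existence of a $\kappa$-bundle. We call the equivalence classes of this preorder \emph{components}. Two tuples $\tu p,\tu q$ are \emph{twins} if $\bigcup_j\{p_j,q_j\}^2$ is coherent. Twins lie in the same component.

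For $i\in[n]$, let $\mathcal B_i$ be the automaton on $Q^n$ with the following edges from $\tu p$ to $\tu q$:
\begin{itemize}
\item an edge labelled by $a\in\Sigma$, when $p_j\xrightarrow{a}q_j$ for all $j$;
\item an edge labelled by $\eps$, when $\tu p$ and $\tu q$ are twins and $p_i=q_i$.
\end{itemize}
Let $B_i(\tu p,\tu q)$ be the language of its paths from $\tu p$ to $\tu q$.

\begin{definition}
A \emph{route} from $\tu p^0$ to $\tu q^k$ is a sequence $\rho=(\tu p^0,\tu q^0,a_1,\tu p^1,\tu q^1,\dots,a_k,\tu p^k,\tu q^k)$ in which $\tu p^l$ and $\tu q^l$ lie in the same component, while $\tu q^{l-1}$ and $\tu p^l$ lie in different components and the letter $a_l$ labels an edge from the former to the latter. For $i\in[n]$, we set
\[
R_i(\rho)=B_i(\tu p^0,\tu q^0)\,a_1\,B_i(\tu p^1,\tu q^1)\cdots a_k\,B_i(\tu p^k,\tu q^k).
\]
\end{definition}

A route never returns to a component it has left. Hence there are finitely many routes, and they can be computed together with their languages.

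\begin{proposition}\label{prop:routes}
Let $\tu p,\tu q\in Q^n$.
\begin{enumerate}
\item If $\rho$ is a route from $\tu p$ to $\tu q$ and $g_i\in\langle R_i(\rho)\rangle$ for all $i$, then some $\kappa$-bundle $\tu u$ from $\tu p$ to $\tu q$ satisfies $\gr(u_i)=g_i$ for all $i$.
\item For each bundle $\tu u$ from $\tu p$ to $\tu q$, there are a route $\rho$ from $\tu p$ to $\tu q$ and pseudowords $w_i\in\overline{R_i(\rho)}$ such that $w_i=_\G u_i$ for all $i$.
\end{enumerate}
\end{proposition}

In the first part, the elements $g_i$ are chosen independently of each other. This is where we need contexts. Observe that a $\kappa$-bundle $\tu v$ between tuples of one component can be \emph{inverted}: if $\tu v'$ is a $\kappa$-bundle in the opposite direction, then so is $\tu v^-=(\tu v'\tu v)^{\omega-1}\tu v'$, and $\gr(v^-_j)=\gr(v_j)^{-1}$ for all $j$.

\begin{lemma}\label{lem:contexts}
Let $\tu u^1,\dots,\tu u^n$ be $\kappa$-bundles from $\tu p$ to $\tu q$, where $\tu p$ and $\tu q$ lie in the same component. There are $\kappa$-bundles $\tu x^i$ from $\tu p$ to $\tu p$ and $\tu y^i$ from $\tu q$ to $\tu q$, all of whose coordinates have value $1$ in the free group, such that $\pi(\tu x^i\tu u^i\tu y^i)$ does not depend on $i$.
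\end{lemma}

\begin{proof}
Take a $\kappa$-bundle $\tu v$ from $\tu q$ to $\tu p$ and put
\[
\tu e^i=(\tu u^i\tu v)^\omega,\qquad \tu x^i=\tu e^1\cdots\tu e^i,\qquad \tu y^i=\tu v\,\tu e^{i+1}\cdots\tu e^n\,\tu v^-.
\]
The values in the free group are trivial. Since $\pi(\tu e^i\tu u^i\tu v)=\pi(\tu e^i)$, we have $\pi(\tu x^i\tu u^i\tu y^i)=\pi(\tu e^1\cdots\tu e^n\tu v^-)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:routes}]
We treat the two parts in turn.

\step{From routes to bundles.}
Bundles can be multiplied, and each letter $a_l$ of the route gives the bundle $(a_l,\dots,a_l)$. By Lemma~\ref{lem:twoway}, it is thus enough to treat the route $(\tu p,\tu q)$ inside one component.

Fix $i$. For each edge of $\mathcal B_i$ from $\tu r$ to $\tu s$, there is a $\kappa$-bundle from $\tu r$ to $\tu s$ whose $i$-th coordinate has the label of the edge as its value. This is clear for a letter. For an $\eps$-edge, choose $\kappa$-words $x_j,y_j$, all equal modulo $\A$, with $r_j\xrightarrow{x_j}r_j$ and $r_j\xrightarrow{y_j}s_j$. As $r_i=s_i$, we may take $x_i^\omega$ in coordinate $i$ and $x_j^\omega y_j$ in each other coordinate $j$.

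An edge on a cycle of $\mathcal B_i$ stays in a component, so its bundle can be inverted. By Lemma~\ref{lem:twoway}, the element $g_i$ labels a two-way path of $\mathcal B_i$ from $\tu p$ to $\tu q$. Multiplying along this path gives a $\kappa$-bundle $\tu u^i$ from $\tu p$ to $\tu q$ with $\gr(u^i_i)=g_i$. Now apply Lemma~\ref{lem:contexts} to $\tu u^1,\dots,\tu u^n$. The diagonal tuple $(x^i_iu^i_iy^i_i)_{i\in[n]}$ is the required bundle.

\step{From bundles to routes.}
Let $\gamma\colon\Sigma^*\to G$ be a morphism to a finite group. Put
\[
\Lambda(\tu r,\tu s)=\bigcup_\rho\gamma(R_1(\rho))\times\dots\times\gamma(R_n(\rho)),
\]
where $\rho$ ranges over the routes from $\tu r$ to $\tu s$. Two consecutive routes can be merged in the component where they meet, so
\begin{equation}\label{eq:compose}
\Lambda(\tu r,\tu s)\Lambda(\tu s,\tu t)\subseteq\Lambda(\tu r,\tu t).
\end{equation}
Let $M$ be the image of $\psi=\varphi\times\gamma$, where $\varphi$ is the transition morphism. For $T\subseteq M$, a \emph{$T$-arc} is a triple $(r,g,s)$ such that some $(Y,g)\in T$ satisfies $(r,s)\in Y$. A \emph{$T$-walk} is a sequence of consecutive $T$-arcs, labelled by the product of their group elements. Say that $T$ is \emph{good} if any $n$ $T$-arcs $(r_j,g_j,s_j)$ satisfy $\tu g\in\Lambda(\tu r,\tu s)$.

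\begin{claim}\label{clm:good}
Every member of $\mathcal P(M)$ is good.
\end{claim}

Let us first see how the claim concludes the proof. By Theorem~\ref{thm:henckell}, the triples $(p_j,\gamma(u_j),q_j)$ are $T$-arcs for a single $T\in\mathcal P(M)$. So some route $\rho$ from $\tu p$ to $\tu q$ satisfies $\gamma(u_i)\in\gamma(R_i(\rho))$ for all $i$. One route works for every $\gamma$: otherwise each of the finitely many routes would fail for some morphism, and all would fail for the product of these morphisms. For this route, compactness gives $w_i\in\overline{R_i(\rho)}$ with $\gamma(w_i)=\gamma(u_i)$ for every $\gamma$.

\step{Proof of Claim~\ref{clm:good}.}
The sets $\{1\}$ and $\{\psi(a)\}$, for $a\in\Sigma$, are good by the definition of routes. Products of good sets are good by~\eqref{eq:compose}. In particular, all singletons are good. It remains to show that $T^\infty$ is good when $T\in\mathcal P(M)$ is. Note that, by~\eqref{eq:compose}, any $n$ $T$-walks \emph{of the same length} have their tuple of labels in the corresponding set $\Lambda$.

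Take $T^\infty$-arcs $(r_j,g_j,r'_j)$ for $j\in[n]$. Each comes from a $T$-walk of length at least $|Q|$, which visits a state twice. Write this walk as $X_jY_j$, where some closed $T$-walk $C_j$ of positive length starts at the end of $X_j$. Let $\ell\ge1$ bound the lengths of all $X_j$ and $Y_j$. The walk $X_jC_j^{2\ell|G|}Y_j$ still has label $g_j$. Cut it as $X'_jD_jY'_j$, with $X'_j$ and $Y'_j$ of length exactly $\ell$. Then $D_j$ is a possibly empty segment of $C_j^{2\ell|G|}$, say from $s_j$ to $t_j$, with label $h_j$. The labels of the $X'_j$ form a tuple in $\Lambda(\tu r,\tu s)$, and those of the $Y'_j$ a tuple in $\Lambda(\tu t,\tu r')$. By~\eqref{eq:compose}, we only need $\tu h\in\Lambda(\tu s,\tu t)$.

Any two states of $C_j$ are joined by arbitrarily long $T$-walks, hence by a $T^\infty$-arc. The pairs of states joined by $T^\infty$-arcs form a coherent set, by Theorem~\ref{thm:henckell}. So any two tuples whose $j$-th coordinates lie on $C_j$ for every $j$ are twins.

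Fix $i$. Starting from $\tu s$, follow each $C_j$ for as many steps as $D_i$ has, following $D_i$ itself in coordinate $i$. We reach a tuple $\tu t'$ with $t'_i=t_i$. These walks have the same length, and the only route from $\tu s$ to its twin $\tu t'$ is $(\tu s,\tu t')$. Hence $h_i\in\gamma(B_i(\tu s,\tu t'))$. Since $\mathcal B_i$ has an $\eps$-edge from $\tu t'$ to $\tu t$, we get $h_i\in\gamma(B_i(\tu s,\tu t))$. This holds for every $i$, so $\tu h\in\Lambda(\tu s,\tu t)$.
\end{proof}

\section{Graph equations in the free pro-aperiodic monoid}\label{sec:schemes}

Bundles only express equalities between variables. To deal with an arbitrary graph $\Gamma=(V,E)$, we now describe the solutions of its equations in $F$. Constraints play no role in this section.

\begin{definition}
Let $Z$ be a linearly ordered alphabet in which each letter $z$ comes with a possibly empty word $c_z$ over the letters smaller than $z$. A morphism $\mu$ from $Z^*$ to a monoid is \emph{admissible} if $\mu(zc_z)=\mu(z)$ for all $z\in Z$. A \emph{scheme} for $\Gamma$ consists of such an alphabet and of words $\sigma_x\in Z^*$, for $x\in V\cup E$, such that $\mu(\sigma_v\sigma_e)=\mu(\sigma_{v'})$ for every admissible $\mu$ and every edge $e\colon v\to v'$.
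\end{definition}

The last condition says that the equalities $\sigma_v\sigma_e=\sigma_{v'}$ can be derived from the relations $zc_z=z$. So the schemes for $\Gamma$ can be effectively enumerated.

\begin{proposition}\label{prop:scheme}
Let $(s_x)_{x\in V\cup E}$ be elements of $F$ such that $s_vs_e=s_{v'}$ for each edge $e\colon v\to v'$. There are a scheme for $\Gamma$ and an admissible morphism $\theta\colon Z^*\to F$ such that $\theta(\sigma_x)=s_x$ for all $x$.
\end{proposition}

\begin{proof}
An \emph{arrow} from $v$ to $v'$ is a triple $(v,y,v')\in V\times F\times V$ such that $s_vy=s_{v'}$. Consecutive arrows are composed by multiplying their labels $y$. The set $\mathcal C$ of arrows is compact, and it contains $c^\omega$ for each of its loops $c$. By Lemma~\ref{lem:F},
\begin{equation}\label{eq:levi}
\text{if two arrows $a,b$ have the same target, then $a=db$ or $b=da$ for an arrow $d$.}
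\end{equation}
Write $a\preceq b$ when $a=pbq$ for some arrows $p,q$. This is a preorder.

\step{Choosing generators.}
For a tuple $B$ of arrows, let $\cl(B)$ be the topological closure of the set of all products of entries of $B$, identity arrows included. It is closed under composition. Let $\mathcal E$ be the set of arrows $(v,s_e,v')$ given by the edges of $\Gamma$, and let $m$ be the least length of a tuple $B$ with $\mathcal E\subseteq\cl(B)$.

Among the sets $\cl(B)\supseteq\mathcal E$ with $B\in\mathcal C^m$, there is a maximal one. Indeed, an arrow $a$ lies in $\cl(B)$ if and only if, for each $\A$-morphism $\alpha$, some product of entries of $B$ has the same ends and the same image under $\alpha$ as $a$. For fixed $\alpha$, this only depends on the ends and the images of the entries. Therefore $\{B\in\mathcal C^m\mid a\in\cl(B)\}$ is closed. Given a chain of sets $\cl(B_\lambda)$, the sets $\{B\in\mathcal C^m\mid\cl(B_\lambda)\subseteq\cl(B)\}$ are thus closed, non-empty and nested. They have a common point, so Zorn's lemma applies.

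Fix such a maximal set $\mathcal D$, and call $B\in\mathcal C^m$ a \emph{basis} if $\cl(B)=\mathcal D$.

\begin{claim}\label{clm:exchange}
Let $B=(b_1,\dots,b_m)$ be a basis, and let $B'$ be obtained by replacing $b_k$ with an arrow $t$. If $b_k\in\cl(B')$, then $B'$ is a basis and $t\preceq b_k\preceq t$.
\end{claim}

\step{Proof of Claim~\ref{clm:exchange}.}
We have $\cl(B')\supseteq\mathcal D$, so equality holds by maximality. Let $B^-$ be $B$ without its $k$-th entry. By minimality of $m$, the set $\cl(B^-)$ contains neither $b_k$ nor $t$. The set $\cl(B^-)\cup\mathcal Cb_k\mathcal C$ is closed and contains all products of entries of $B$, so it contains $t$. Hence $t\preceq b_k$, and symmetrically $b_k\preceq t$.\hfill$\triangleleft$

\medskip
From now on, $B$ is a \emph{sorted} basis: if $j<k$ and $b_j\preceq b_k$, then $b_k\preceq b_j$. Any basis can be sorted by repeatedly choosing a maximal entry among those that remain. A \emph{$k$-substitute} is an arrow that yields a basis when it replaces $b_k$. By Claim~\ref{clm:exchange}, that basis is still sorted.

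\begin{claim}\label{clm:peel}
Let $j<k$ and let $t$ be a $k$-substitute with the same target as $b_j$. Then $t=t'b_j$ for some $k$-substitute $t'$.
\end{claim}

\step{Proof of Claim~\ref{clm:peel}.}
By Claim~\ref{clm:exchange}, any arrow $t'$ with $t=t'b_j$ is a $k$-substitute. By~\eqref{eq:levi}, we may thus assume that $b_j=dt$. Then $b_j\preceq t\preceq b_k$, so $t\preceq b_k\preceq b_j$ because $B$ is sorted. Write $t=pb_jq=(pd)tq$. Iterating and taking the limit gives $t=(pd)^\omega tq^\omega$. By aperiodicity, $pb_j=(pd)t=t$, so we can take $t'=p$.\hfill$\triangleleft$

\step{The invariants.}
We build $Z$ in $m$ stages, each new letter being larger than the previous ones. Each letter $z$ \emph{represents} an arrow, whose label is $\theta(z)$. So the letters are the edges of a graph on $V$, and each path in this graph represents an arrow.

We also maintain a spanning forest of this graph, directed away from its roots, and a word $f_r$ for each root $r$. Let $\beta_v\in Z^*$ be the path of the forest that leads to $v$ from its root. After stage $k$, the following will hold.
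\begin{enumerate}
\item[(a)] The morphism $\theta$ is admissible. Each of $b_1,\dots,b_k$ is represented by a letter, and each edge of the forest represents one of them. Each $f_r$ is either empty or a letter representing $c^\omega$, where $c$ is a loop at $r$ and a product of arrows among $b_1,\dots,b_k$.
\item[(b)] Each letter $z\colon v\to v'$ has both ends in one tree. If $r$ is the root of that tree, $\mu$ is an admissible morphism into a monoid, and $h$ is an element of this monoid with $h\mu(f_r)=h$, then $h\mu(\beta_vz)=h\mu(\beta_{v'})$.
\item[(c)] The set $P$ of arrows represented by paths is topologically closed.
\end{enumerate}
By induction on length, (b) extends from letters to paths. Initially $Z$ is empty, every vertex is a root, and every $f_r$ is empty.

\step{Stage $k$.}
Let $r$ be the root of the tree that contains the target of $b_k$. Applying Claim~\ref{clm:peel} backwards along the forest path from $r$ to this target, we obtain a $k$-substitute $t$ from some vertex $v$ to $r$.

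Suppose that $f_r$ represents $c^\omega$. Applying the same claim backwards around $c$ gives, for each $n$, an arrow $t_n$ such that $t=t_nc^n$. Passing to a convergent subsequence, we get $t=t_\infty c^\omega$, hence $tc^\omega=t$.

Replace $b_k$ by $t$ in the basis, and add a letter $b$ representing $t$, with $c_b=f_r$. By what precedes, $\theta$ remains admissible. There are two cases, and (a) will be clear in both.

\step{Case 1: $v$ is not in the tree of $r$.}
We add $b$ to the forest, so that $r$ is no longer a root. For a vertex $w$ of its former tree, $\beta_w$ is replaced by $\beta_vb\beta_w$. Property (b) is trivial for the letter $b$. For every $h$ and every admissible $\mu$, the element $h'=h\mu(\beta_vb)$ satisfies $h'\mu(f_r)=h'$. The former property (b), applied to $h'$, thus gives (b) for the letters of the former tree of $r$. Nothing changes for the other letters. No path uses $b$ twice, so $P$ becomes $P\cup PtP$, which is closed by compactness.

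\step{Case 2: $v$ is in the tree of $r$.}
Let $c$ now be the loop represented by $\beta_vb$. We keep the forest and add a second letter $f$, representing $c^\omega$, with $c_f=\beta_vb$. This letter takes over the role of $f_r$. In the verification below, $f_r$ denotes the former word.

Suppose that $\mu$ is admissible and $h\mu(f)=h$. This is already (b) for the letter $f$. Next,
\[
h\mu(\beta_vb)=h\mu(f\beta_vb)=h\mu(f)=h,
\]
which is (b) for the letter $b$. It follows that $h\mu(f_r)=h\mu(\beta_vbf_r)=h\mu(\beta_vb)=h$, so (b) still holds for the older letters.

For (c), let $C=\{c^n\mid n\ge0\}\cup\{c^\omega\}$. This set is compact, because $c^n$ converges to $c^\omega$. So $P'=P\cup PtCP$ is closed, and we show that it is the new set of represented arrows. All its elements are represented by paths, and it contains $P$, $t$ and $c^\omega=cc^\omega$. It suffices to check that it is closed under composition. Let $d\in C$, and let $y\in P$ go from $r$ to $v$. The arrow $td$ can be written as a product ending with $t$, so its label $h$ satisfies $h\theta(f_r)=h$. By the former property (b), the label of $tdy$ is $h\theta(\beta_v)$. Hence $tdyt=tdc\in tC$, and $P'$ is closed under composition.

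\step{The scheme.}
After stage $m$, the closed set $P$ contains all products of entries of a basis, so it contains $\mathcal E$. For each edge $e\colon v\to v'$, let $\sigma_e$ be a path representing $(v,s_e,v')$. For each root $r$, add a last letter $z_r$, which represents no arrow, with $c_{z_r}=f_r$ and $\theta(z_r)=s_r$. The morphism $\theta$ remains admissible, since $f_r$ is empty or represents a loop at $r$. For $v$ in the tree of $r$, put $\sigma_v=z_r\beta_v$. Then $\theta(\sigma_x)=s_x$ for all $x$. Finally, (b) for the path $\sigma_e$ and $h=\mu(z_r)$ gives $\mu(\sigma_v\sigma_e)=\mu(\sigma_{v'})$ for every admissible $\mu$.
\end{proof}

\section{Graph systems and the join of $\A$ and $\Hv$}\label{sec:join}

It is not enough to solve a system modulo $\A$ and modulo $\G$ separately. Take one vertex $v$ with one loop $e$. Let $L_v=ba^*$, and let $L_e$ consist of the words over $\{a,b\}$ whose longest suffix in $a^*$ has odd length. Then $(ba^\omega,a)$ is an $\A$-solution and $(b,(ba)^\omega)$ is a $\G$-solution. But every $\A$-solution has $u_e\in\overline{a(aa)^*}$, so it violates the equation when lengths are counted modulo $2$.

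We therefore describe the values that the $\A$-solutions take in groups. Let $\mathcal S=(\Gamma,(L_x))$ be a graph system. Fix an automaton without $\eps$-edges such that each $L_x$ is a union of languages $L_{p,q}$, and let $N$ be its number of states. Given a scheme, define an endomorphism $\tau$ of $Z^*$, by induction on the order of the letters, by
\[
\tau(z)=z\,\tau(c_z)^N.
\]

\begin{definition}\label{def:reduct}
A \emph{reduct} of $\mathcal S$ is a graph system $(\Gamma,(R_x))$ obtained as follows.
\begin{enumerate}
\item Choose a scheme for $\Gamma$, and write $\tau(\sigma_x)=z_{x,1}\cdots z_{x,\ell_x}$ with $z_{x,k}\in Z$.
\item For each $x$, choose states $q_{x,0},\dots,q_{x,\ell_x}$ such that $L_{q_{x,0},q_{x,\ell_x}}\subseteq L_x$.
\item For each letter $z$ that occurs in these words, list all its positions $(x_1,k_1),\dots,(x_n,k_n)$. Choose a route $\rho_z$ from $(q_{x_i,k_i-1})_{i\in[n]}$ to $(q_{x_i,k_i})_{i\in[n]}$, and put $R_{x_i,k_i}=R_i(\rho_z)$.
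\item Put $R_x=R_{x,1}\cdots R_{x,\ell_x}$.
\end{enumerate}
\end{definition}

Each scheme gives finitely many reducts, which can be computed. So the reducts of $\mathcal S$ can be effectively enumerated.

\begin{proposition}\label{prop:reducts}
Let $\mathcal S$ be a graph system.
\begin{enumerate}
\item For each reduct $(\Gamma,(R_x))$ and all $\kappa$-words $w_x\in\overline{R_x}$, the system $\mathcal S$ has an $\A$-solution $(u_x)$ made of $\kappa$-words such that $u_x=_\G w_x$ for all $x$.
\item For each $\A$-solution $(u_x)$ of $\mathcal S$, there are a reduct $(\Gamma,(R_x))$ and pseudowords $w_x\in\overline{R_x}$ such that $u_x=_\G w_x$ for all $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
We keep the notation of Definition~\ref{def:reduct}.

\step{From reducts to solutions.}
By Lemma~\ref{lem:twoway}, we can write $\gr(w_x)=g_{x,1}\cdots g_{x,\ell_x}$ with $g_{x,k}\in\langle R_{x,k}\rangle$. Apply the first part of Proposition~\ref{prop:routes} to each route $\rho_z$. We obtain elements $\lambda_z\in F$ and $\kappa$-words $u_{x,k}$ such that
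\[
q_{x,k-1}\xrightarrow{u_{x,k}}q_{x,k},\qquad \gr(u_{x,k})=g_{x,k},\qquad \pi(u_{x,k})=\lambda_{z_{x,k}}.
\]
Put $\lambda_z=1$ for the letters that do not occur. Define a morphism $\mu\colon Z^*\to F$ inductively by $\mu(z)=\lambda_z\,\mu(c_z)^\omega$. It is admissible by aperiodicity.

\begin{claim}\label{clm:pump}
Let $y\in Z^*$ and $\tau(y)=z_1\cdots z_\ell$. Suppose that $r_0\xrightarrow{v_1}r_1\cdots\xrightarrow{v_\ell}r_\ell$ for $\kappa$-words $v_k$ with $\pi(v_k)=\lambda_{z_k}$. Then there is a $\kappa$-word $v$ such that $r_0\xrightarrow{v}r_\ell$, $\gr(v)=\gr(v_1\cdots v_\ell)$ and $\pi(v)=\mu(y)$.
\end{claim}

Applied to $y=\sigma_x$, the claim gives $\kappa$-words $u_x\in\overline{L_x}$ with $\gr(u_x)=\gr(w_x)$ and $\pi(u_x)=\mu(\sigma_x)$. Since $\mu$ is admissible, they form an $\A$-solution.

\step{Proof of Claim~\ref{clm:pump}.}
The claim holds for the empty word, and it holds for a product when it holds for both factors. It is thus enough to prove it for a letter $z$, assuming it for $c_z$.

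As $\tau(z)=z\tau(c_z)^N$, the given sequence consists of $v_1$ followed by $N$ blocks, each corresponding to $\tau(c_z)$. By assumption, the blocks can be replaced by $\kappa$-words $t_1,\dots,t_N$ that lead between the same states, have the same values in the free group, and satisfy $\pi(t_k)=\mu(c_z)$. Two of the $N+1$ states at the boundaries of the blocks are equal, so some factor $t_{i+1}\cdots t_j$ with $i<j$ labels a loop at that state. Put
\[
v=v_1\,t_1\cdots t_j\,(t_{i+1}\cdots t_j)^\omega\,t_{j+1}\cdots t_N.
\]
The inserted factor changes neither the end states nor the value in the free group, and $\pi(v)=\lambda_z\mu(c_z)^\omega=\mu(z)$.\hfill$\triangleleft$

\step{From solutions to reducts.}
Apply Proposition~\ref{prop:scheme} to $s_x=\pi(u_x)$, obtaining a scheme and a morphism $\theta$. Since $\theta$ is admissible, induction on the letters gives $\theta\circ\tau=\theta$. Hence $\pi(u_x)=\theta(z_{x,1})\cdots\theta(z_{x,\ell_x})$. By Lemma~\ref{lem:F}, we can write $u_x=u_{x,1}\cdots u_{x,\ell_x}$ with $\pi(u_{x,k})=\theta(z_{x,k})$. This includes the case $\ell_x=0$, in which $u_x=\eps$ because $\{\eps\}$ is star-free.

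As $u_x\in\overline{L_x}$, we can choose states as in Definition~\ref{def:reduct} with $q_{x,k-1}\xrightarrow{u_{x,k}}q_{x,k}$. The factors at the positions of a letter $z$ form a bundle. The second part of Proposition~\ref{prop:routes} provides the routes $\rho_z$, hence a reduct, and pseudowords $w_{x,k}\in\overline{R_{x,k}}$ with $w_{x,k}=_\G u_{x,k}$. We take $w_x=w_{x,1}\cdots w_{x,\ell_x}$.
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $\Hv$ be a variety of groups. A graph system has an $(\A\vee\Hv)$-solution if and only if one of its reducts has an $\Hv$-solution.
\end{corollary}

\begin{proof}
The implication from left to right follows from the second part of Proposition~\ref{prop:reducts}.

Conversely, let $(w_x)$ be an $\Hv$-solution of a reduct, and let $\gamma$ be an $\Hv$-morphism. Choose finite words $w'_x\in R_x$ with $\gamma(w'_x)=\gamma(w_x)$. The first part of Proposition~\ref{prop:reducts} turns them into an $\A$-solution of the original system whose image under $\gamma$ satisfies the equations. The set of such $\A$-solutions is closed. By compactness, one of them works for every $\gamma$, and it is an $(\A\vee\Hv)$-solution.
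\end{proof}

\section{Applications}\label{sec:appl}

We can now prove the result stated in the introduction.

\begin{theorem}\label{thm:main}
Let $\Hv$ be a variety of groups.
\begin{enumerate}
\item If $\Hv$ is hyperdecidable, then so is $\A\vee\Hv$.
\item If $\Hv$ is $\kappa$-reducible, then so is $\A\vee\Hv$.
\item If $\Hv$ is $\kappa$-tame, then so is $\A\vee\Hv$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal S$ be a graph system.

\step{Proof of 1.}
We run two searches in parallel. The first enumerates the reducts of $\mathcal S$ and tests each for an $\Hv$-solution. By Corollary~\ref{cor:transfer}, it succeeds exactly when $\mathcal S$ has an $(\A\vee\Hv)$-solution. The second enumerates the products $\eta$ of an $\A$-morphism and an $\Hv$-morphism, and looks for one such that no choice of elements in the finite sets $\eta(L_x)$ satisfies the equations. By compactness, it succeeds exactly when $\mathcal S$ has no $(\A\vee\Hv)$-solution.

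\step{Proof of 2.}
If $\mathcal S$ has an $(\A\vee\Hv)$-solution, then some reduct has an $\Hv$-solution, hence one made of $\kappa$-words $w_x$. The first part of Proposition~\ref{prop:reducts} gives an $\A$-solution of $\mathcal S$ made of $\kappa$-words $u_x=_\G w_x$. It is also an $\Hv$-solution.

\step{Proof of 3.}
The join of two recursively enumerable varieties is recursively enumerable. Equality of $\kappa$-words is decidable modulo $\A$ by McCammond's theorem~\cite{McC01}, and modulo $\Hv$ by assumption. So it is decidable modulo the join, and we conclude by part~2.
\end{proof}

The varieties $\G$ and $\mathbf{Ab}$ of all groups and of abelian groups are hyperdecidable and $\kappa$-tame~\cite{Ash91,AS00,AD05}. The varieties $\G_p$ of $p$-groups and $\G_{\mathrm{nil}}$ of nilpotent groups are hyperdecidable, being tame for larger signatures~\cite{Ste01,Alm02,Ali17}. This gives the following.

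\begin{corollary}
The varieties $\A\vee\G$ and $\A\vee\mathbf{Ab}$ are hyperdecidable and $\kappa$-tame. The varieties $\A\vee\G_{\mathrm{nil}}$ and $\A\vee\G_p$, for each prime $p$, are hyperdecidable.
\end{corollary}

Membership, separation and covering for these joins are the special cases given by parallel edges. Arbitrary graphs also give semidirect products. Let $g\W$ be the variety of finite categories generated by $\W$. Almeida~\cite{Alm99} proved that $\W*\V$ has decidable membership whenever $\V$ is hyperdecidable and $g\W$ is decidable and of finite vertex rank, that is, defined by identities on graphs with boundedly many vertices. This condition holds for every decidable local variety, as well as for the varieties $\mathbf J$ and $\mathbf{Com}$ of $\mathcal J$-trivial and of commutative monoids.

\begin{corollary}
If $\Hv$ is a hyperdecidable variety of groups and $g\W$ is decidable and of finite vertex rank, then $\W*(\A\vee\Hv)$ has decidable membership. In particular, this is the case for $\mathbf J*(\A\vee\G)$ and $\mathbf{Com}*(\A\vee\G)$.
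\end{corollary}

Decidable membership for $\Hv$ would not suffice in these results, since Auinger and Steinberg~\cite{AuS03} constructed a decidable variety of groups $\mathbf U$ for which $\A\vee\mathbf U$ is undecidable.

\section{Conclusion}

Contexts that groups can cancel reduce graph systems over $\A\vee\Hv$ to graph systems over $\Hv$, in a way that does not depend on $\Hv$. The resulting algorithm comes with no complexity bound, because our proof of Proposition~\ref{prop:scheme} gives no control over the size of the scheme. It would be useful to know whether a finite set of reducts of bounded size always suffices.

Another question concerns arbitrary systems of word equations, for instance over $\A\vee\mathbf{Ab}$. Section~\ref{sec:schemes} is the only place where we used the shape of the equations, so it is the part that would need a replacement.

\begin{thebibliography}{99}\small
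\bibitem{ABR92} D. Albert, R. Baldinger and J. Rhodes. Undecidability of the identity problem for finite semigroups. \emph{J. Symbolic Logic} 57 (1992), 179--192.
\bibitem{Ali17} K. Alibabaei. The pseudovariety of all nilpotent groups is tame. arXiv:1712.09547.
\bibitem{Alm95} J. Almeida. \emph{Finite Semigroups and Universal Algebra}. World Scientific, 1995.
\bibitem{Alm99} J. Almeida. Hyperdecidable pseudovarieties and the calculation of semidirect products. \emph{Int. J. Algebra Comput.} 9 (1999), 241--261.
\bibitem{Alm02} J. Almeida. Dynamics of implicit operations and tameness of pseudovarieties of groups. \emph{Trans. Amer. Math. Soc.} 354 (2002), 387--411.
\bibitem{Alm25} J. Almeida. Pseudovarieties of semigroups. arXiv:2503.22546.
\bibitem{AAZ99} J. Almeida, A. Azevedo and M. Zeitoun. Pseudovariety joins involving $\mathcal J$-trivial semigroups. \emph{Int. J. Algebra Comput.} 9 (1999), 99--112.
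\bibitem{AC09} J. Almeida and A. Costa. Infinite-vertex free profinite semigroupoids and symbolic dynamics. \emph{J. Pure Appl. Algebra} 213 (2009).
\bibitem{ACZ05} J. Almeida, J. C. Costa and M. Zeitoun. Tameness of pseudovariety joins involving R. \emph{Monatsh. Math.} 146 (2005), 89--111.
\bibitem{ACZ17} J. Almeida, J. C. Costa and M. Zeitoun. Reducibility of pointlike problems. \emph{Semigroup Forum} 94 (2017). arXiv:1507.03076.
\bibitem{AD05} J. Almeida and M. Delgado. Tameness of the pseudovariety of abelian groups. \emph{Int. J. Algebra Comput.} 15 (2005).
\bibitem{AS00} J. Almeida and B. Steinberg. On the decidability of iterated semidirect products and applications to complexity. \emph{Proc. London Math. Soc.} 80 (2000), 50--74.
\bibitem{Ash91} C. J. Ash. Inevitable graphs: a proof of the type II conjecture and some related decision procedures. \emph{Int. J. Algebra Comput.} 1 (1991), 127--146.
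\bibitem{AuS03} K. Auinger and B. Steinberg. On the extension problem for partial permutations. \emph{Proc. Amer. Math. Soc.} 131 (2003), 2693--2703.
\bibitem{Cos01} J. C. Costa. Some pseudovariety joins involving locally trivial semigroups. \emph{Semigroup Forum} 64 (2001).
\bibitem{FGG09} J. Fountain, G. Gomes and V. Gould. Membership of $\A\vee\G$ for classes of finite weakly abundant semigroups. \emph{Period. Math. Hungar.} 59 (2009).
\bibitem{Gro21} N. Grosshans. A note on the join of varieties of monoids with LI. \emph{MFCS 2021}, LIPIcs 202, article 51.
\bibitem{Hen88} K. Henckell. Pointlike sets: the finest aperiodic cover of a finite semigroup. \emph{J. Pure Appl. Algebra} 55 (1988), 85--126.
\bibitem{HRSa} K. Henckell, J. Rhodes and B. Steinberg. Aperiodic pointlikes and beyond. \emph{Int. J. Algebra Comput.} 20 (2010), 287--305.
\bibitem{HRSb} K. Henckell, J. Rhodes and B. Steinberg. A profinite approach to stable pairs. \emph{Int. J. Algebra Comput.} 20 (2010), 269--285.
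\bibitem{McC01} J. McCammond. Normal forms for free aperiodic semigroups. \emph{Int. J. Algebra Comput.} 11 (2001).
\bibitem{PZ23} T. Place and M. Zeitoun. Group separation strikes back. \emph{LICS 2023}. arXiv:2205.01632.
\bibitem{Sch65} M.-P. Sch\"utzenberger. On finite monoids having only trivial subgroups. \emph{Inform. Control} 8 (1965), 190--194.
\bibitem{Ste98} B. Steinberg. On pointlike sets and joins of pseudovarieties. \emph{Int. J. Algebra Comput.} 8 (1998).
\bibitem{Ste01} B. Steinberg. Inevitable graphs and profinite topologies: some solutions to algorithmic problems in monoid and automata theory, stemming from group theory. \emph{Int. J. Algebra Comput.} 11 (2001), 25--71.
\end{thebibliography}

\appendix
\section{Missing proofs}

\begin{proof}[Proof of Lemma~\ref{lem:F}]
An $\A$-morphism $\alpha$ induces a morphism on $F$. For $s\in F$, let $K_s$ be the star-free language of the words with image $\alpha(s)$. The product $K_sK_t$ is star-free, so membership in its closure only depends on the image under $\pi$. This closure contains the product of a preimage of $s$ and a preimage of $t$. It therefore contains every $w$ with $\pi(w)=st$.

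For the first part, it follows that the closed set of pairs $(u,v)$ with $uv=w$, $\alpha(u)=\alpha(s)$ and $\alpha(v)=\alpha(t)$ is non-empty. By compactness, one pair works for every $\alpha$.

For the second part, the open sets $\overline{K_sK_t}$ and $\overline{K_{s'}K_{t'}}$ intersect, so some finite word lies in both $K_sK_t$ and $K_{s'}K_{t'}$. Comparing its two factorisations gives an element $d\in F$ for which one of the two alternatives holds under $\alpha$. By compactness, one $d$ has this property for every $\alpha$. If the first alternative failed under some $\alpha$ and the second under some $\alpha'$, both would fail under $\alpha\times\alpha'$. So one of them holds in $F$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twoway}]
We show that the labels of the two-way paths from $p$ to $q$ are the values of the $\kappa$-words $w$ with $p\xrightarrow{w}q$.

If an edge from $r$ to $s$ with label $a$ lies on a cycle, choose a word $v$ leading from $s$ to $r$. The $\kappa$-word $(va)^{\omega-1}v$ leads from $s$ to $r$ and has value $a^{-1}$. This proves one inclusion.

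For the other, we use induction on a term for $w$. Words and products are immediate. Let $w=t^{\omega-1}$, let $N$ be the number of states, and choose $n>N$ such that $\varphi(w)=\varphi(t)^{n!-1}$. There is a sequence of $n!-1$ steps from $p$ to $q$, each of the form $r\xrightarrow{t}s$. By induction, each step yields a two-way path with label $\gr(t)$. Some $d$ consecutive steps, with $1\le d\le N$, form a closed two-way path. Such a path stays in a strongly connected component, so it can be reversed. Inserting $n!/d$ copies of its reverse gives a two-way path with label $\gr(t)^{-1}=\gr(w)$.

Finally, an automaton for $LL'$ is obtained from disjoint automata for $L$ and $L'$ by adding $\eps$-edges from the final states of the first to the initial states of the second. These edges lie on no cycle, so an accepting two-way path uses exactly one of them. Hence $\langle LL'\rangle=\langle L\rangle\langle L'\rangle$.
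\end{proof}

\end{document}
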